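\documentclass[11pt]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\,{\rm d}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\step}[2]{\medskip\noindent\textbf{#1.} \textit{#2}.}

\title[Amplitude Singularities and Bounded Entropy Solutions]{Formation of Amplitude Singularities and Nonexistence of Bounded Entropy Solutions for the One-Dimensional Compressible Euler Equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study whether bounded initial data produce bounded entropy solutions of the one-dimensional nonisentropic Euler equations for a polytropic gas, as they do in the isentropic case. The answer is negative for every adiabatic exponent, even when the oscillation of the data is arbitrarily small. Arbitrarily close to any constant state in the uniform norm, we find continuous data whose solution is shock-free and unique until a finite time, at which the density, pressure, temperature, and speed all tend to infinity. Hence the Glimm--Lax existence theorem does not extend to the full Euler system. Other data of the same kind produce a vacuum in finite time. We also prove that, for Baire-generic continuous data, no entropy solution with bounded pressure exists, even locally in space and time. The mechanism is the unbounded amplification of weak compression waves by multiple reflection in an almost constant entropy profile. We first prescribe the waves along one particle path, and then recover the initial data by solving the equations in the space direction.
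\end{abstract}

\maketitle

\section{Introduction}

In the Lagrangian mass coordinate $x$, the planar motion of an inviscid gas obeys
\begin{align}
&v_t-u_x=0,\label{E1}\\
&u_t+p_x=0,\label{E2}\\
&\big(e+\tfrac12u^2\big)_t+(pu)_x=0.\label{E3}
\end{align}
Here $v=1/\rho$, $u$, $p$, and $e$ stand for specific volume, velocity, pressure, and internal energy. We work with a polytropic gas, whose entropy $S$ and temperature $\theta$ are given by
\begin{equation}\label{gas}
p=K\exp(S/c_v)\,v^{-\gamma},\qquad e=c_v\theta=\frac{pv}{\gamma-1},
\end{equation}
with constants $K,c_v>0$ and $\gamma>1$. Weak solutions are required to satisfy $S_t\ge0$. Freezing $S$ in \eqref{E1}--\eqref{E2} gives the isentropic equations.

For general strictly hyperbolic systems with genuinely nonlinear or linearly degenerate fields, Glimm's method \cite{Glimm} yields global entropy solutions when the data have small total variation; see \cite{Dafermos}. This paper concerns data that are bounded, or even uniformly close to a constant, with no condition on their variation.

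For the isentropic equations, such data are well understood. Glimm and Lax \cite{GL} proved global existence for a class of genuinely nonlinear $2\times2$ systems, including this one, when the data have small oscillation; see \cite{BCM,CFK} for later developments. For large bounded data, invariant regions give a uniform bound in Eulerian coordinates, and compensated compactness then gives a global bounded entropy solution \cite{DCL,DiPerna83,LPS,LPT}.

For the nonisentropic equations, the known bounds involve the variation of the data. Temple and Young \cite{TY} obtained long-time existence for data of large variation and correspondingly small amplitude. Qu and Xin \cite{QX} obtained long-time existence for periodic data with small variation per period. For $C^1$ solutions, Chen, Young, and Zhang \cite{CYZ} bounded the density and velocity when the entropy has finite total variation, and time-dependent lower bounds for the density are proved in \cite{CCZ,CPZ} for $C^2$ entropy of finite variation.

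In the negative direction, resonant instability and amplitude blowup are known for specially designed $3\times3$ systems \cite{BJ,Jenssen,JMR,Young}. For the Euler equations themselves, there are self-similar implosions of large amplitude \cite{CSV,MRRS}, and interactions of sufficiently strong waves can open a vacuum \cite{CEJ}. Closest in spirit to our work, Zababakhin \cite{Zab} argued on physical grounds that a plane shock can grow without bound in a self-similar stack of heavy and light layers. None of these results applies to small perturbations of a constant state of \eqref{E1}--\eqref{E3}.

To our knowledge, it has remained open whether the Glimm--Lax theorem, or any existence theorem in $L^\infty$, holds for \eqref{E1}--\eqref{E3}. We settle this question through the following three results, stated precisely in \S\ref{sec:main}.

\smallskip
\noindent(i). \textit{Blowup of the amplitude for small data.}
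There are continuous, compactly supported, arbitrarily small perturbations of any constant state for which $\rho$, $p$, $\theta$, and $|u|$ tend to infinity at a finite time. The initial velocity and pressure are Lipschitz and have small variation. Before the blowup, the solution has no shocks and no vacuum, and it is unique among entropy solutions with bounded pressure.

\smallskip
\noindent(ii). \textit{Formation of a vacuum for small data.}
For other data with the same properties, the density tends to zero at a finite time.

\smallskip
\noindent(iii). \textit{Generic nonexistence.}
Outside a meager set of bounded continuous data, there is no entropy solution with bounded pressure near any point of the initial line.

\smallskip
Our starting point is the work of G.~Chen, G.-Q.~Chen, and S.~Zhu \cite{CCZ} on gradient blowup. They build flows in which an entropy gradient cancels or creates a compression, by prescribing the interaction first and obtaining the initial data from Goursat problems solved backward or sideways. They also integrate the Riccati equations of Lax \cite{Lax} with respect to $x$ instead of $t$. We use both devices. Along the path $x=0$ we prescribe infinitely many weak forward compressions of small total strength. Each is reflected by its own entropy layer in $x>0$, and all the echoes return to $x=0$ at the same instant. The flow in $x<0$ that delivers these compressions is then found by a sideways evolution, controlled by the Riccati equations in $x$.

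The new ingredient is that a layer with arbitrarily small entropy oscillation can return an echo that is arbitrarily large compared with the incident compression. The strengths of the compressions can therefore be summable while those of the echoes are not. That multiple reflections in a fine medium accumulate is familiar from linear wave propagation \cite{CZ,OA}; the form needed here is proved in \S\ref{sec:lin}.

The rest of the paper is arranged as follows. Section 2 fixes the notation and the basic equations. Section 3 states the main results and carries out the sideways construction in $x<0$. Section 4 establishes the amplification phenomenon and constructs the flow in $x>0$. Section 5 proves uniqueness and generic nonexistence, and Section 6 comments on the scope of the results. The appendix proves a stability estimate that does not depend on the regularity of the entropy.

\section{Basic setup}

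We always take initial data $(v_0,u_0,S_0)$ for which $(\log v_0,u_0,S_0)$ is bounded, and we write $p_0$ for the initial pressure.

\begin{definition}
Let $I$ be an open interval. A measurable function $(v,u,S)$ with $v>0$ is an \emph{entropy solution} on $[0,T)\times I$ if $v,u,S,e+\frac12u^2,p,pu$ belong to $L^1_{\rm loc}([0,T)\times I)$, equations \eqref{E1}--\eqref{E3} hold weakly with the given initial data, and
\[
\iint S\phi_t\dd x\dd t+\int S_0\,\phi(0,x)\dd x\le0\qquad\text{for all }0\le\phi\in C_c^\infty([0,T)\times I).
\]
\end{definition}

\begin{definition}
A function $(v,u,S)$ is a \emph{shock-free solution} on $[0,T)\times\RR$ if $S=S(x)$ is bounded and continuous, $u$, $p$, and $1/p$ are bounded and Lipschitz on $[0,T']\times\RR$ for each $T'<T$, and \eqref{E1}--\eqref{E2} hold almost everywhere.
\end{definition}

A shock-free solution satisfies $e_t=-pv_t$, hence \eqref{E3}, so it is an entropy solution.

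The equations are invariant under dilations of $(t,x)$ and under the maps
\[
(v,u,p)(t,x)\mapsto\big(\mu v,\ \nu u+u_1,\ \mu^{-1}\nu^2p\big)(t,\mu x/\nu),\qquad \mu,\nu>0,\quad u_1\in\RR,
\]
which change $S$ by a constant. Thus all constant states are equivalent. Put $\kappa=\frac{\gamma+1}{\gamma-1}>1$, and define $a,\sigma>0$ by
\begin{equation}\label{asigma}
p=\frac{a^{\kappa+1}}{\kappa+1},\qquad v=\frac{\sigma a^{1-\kappa}}{\kappa-1}.
\end{equation}
Then $S=\gamma c_v\log\sigma+\text{const}$, and $\theta$ is a constant multiple of $\sigma a^2$. Our reference state is $(a,u,\sigma)=(1,0,1)$. For $\sigma=\sigma(x)$ and $U=(a,u)$, equations \eqref{E1}--\eqref{E2} become
\begin{equation}\label{sys}
A(x,a)U_t+JU_x=0,\qquad
A=a^{-\kappa}\begin{pmatrix}\sigma(x)&0\\0&1\end{pmatrix},\quad
J=\begin{pmatrix}0&1\\1&0\end{pmatrix}.
\end{equation}
We write $|U|=|a|+|u|$.

We use the following classical facts on mixed problems; see \cite{LiYu}. Consider a smooth quasilinear $2\times2$ system on a half-line, with one positive and one negative speed, and prescribe the incoming Riemann variable on the boundary. Suppose that the data are smooth, constant far away, and compatible to all orders at the corner. Then there is a unique local smooth solution, and disturbances enter a constant state at the characteristic speed. The solution continues as long as it stays in a compact part of the state space and its first derivatives stay bounded.

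\subsection{Isentropic case}
When $\sigma\equiv1$, we regard $x$ as the evolution variable. Set
\[
s=u+a,\qquad r=u-a,\qquad D_\pm=\partial_x\pm a^{-\kappa}\partial_t.
\]
Then \eqref{sys} reads
\begin{equation}\label{diag}
D_+s=0,\qquad D_-r=0.
\end{equation}
The integral curves of $D_+$ and $D_-$ are the forward and backward characteristics. The next lemma is the form of Lax's equations that we need; compare \cite[\S3.2]{CCZ}.

\begin{lemma}
For a smooth solution of \eqref{diag}, the functions $\alpha=a^{-\kappa/2}s_t$ and $\beta=a^{-\kappa/2}r_t$ satisfy
\begin{equation}\label{ric}
D_+\alpha=m(a)\,\alpha^2,\qquad D_-\beta=m(a)\,\beta^2,\qquad m(a)=\tfrac\kappa2a^{-1-\kappa/2}.
\end{equation}
\end{lemma}

\begin{proof}
Differentiating \eqref{diag} in $t$ gives
\[
D_+s_t=\tfrac\kappa2a^{-\kappa-1}(s_t-r_t)s_t,\qquad D_-r_t=\tfrac\kappa2a^{-\kappa-1}(r_t-s_t)r_t.
\]
Also $D_+a=-a^{-\kappa}r_t$ and $D_-a=-a^{-\kappa}s_t$. The factor $a^{-\kappa/2}$ therefore removes the mixed terms.
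\end{proof}

\subsection{Nonisentropic case}
On $Q=[-1,0]\times[0,\infty)$ we consider \eqref{sys} with
\begin{equation}\label{ibvp}
U(-1,x)=(1,0),\qquad (u+a)(t,0)=b(t).
\end{equation}

\begin{definition}
A \emph{profile} is a function $\sigma$ with $\sigma-1\in C_c^\infty((0,\infty))$ and $\frac12\le\sigma\le2$. A pair $(\sigma,b)$ is \emph{admissible} if
\begin{enumerate}
\item[(i)] $\sigma$ is a profile;
\item[(ii)] $b\in C^\infty([-1,0])$ is nondecreasing, equals $1$ near $t=-1$, and is constant near $t=0$;
\item[(iii)] problem \eqref{sys}, \eqref{ibvp} has a smooth solution with $a>0$ on all of $Q$.
\end{enumerate}
\end{definition}

The solution of an admissible pair equals $(1,0)$ as long as $b=1$. It also equals $(1,0)$ for $x\ge2$, since the sound speed in that state is $\sigma^{-1/2}<2$.

The following lemma is proved in Appendix A. The essential point is that its constants involve no derivative of $\sigma$.

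\begin{lemma}\label{stab}
Let $N\ge2$ and $\Lambda\ge1$. There are $\omega_0,C>0$, depending only on $N,\Lambda,\kappa$, with the following property. Let $\sigma$ be a profile. Let $\hat U=(\hat a,\hat u)$ be smooth on $Q$ and constant for large $x$, with
\[
\Lambda^{-1}\le\hat a\le\Lambda,\qquad|\partial_t^j\hat U|\le\Lambda\quad\text{for }1\le j\le N+1.
\]
Suppose that $\cE=A(x,\hat a)\hat U_t+J\hat U_x$ vanishes near $t=-1$, and that
\[
\omega:=\sum_{j=0}^N\sup_t\|\partial_t^j\cE(t,\cdot)\|_{L^2(0,\infty)}\le\omega_0.
\]
Then \eqref{sys} has a smooth solution $U$ on $Q$, with $a>0$, such that $U=\hat U$ near $t=-1$, $u+a=\hat u+\hat a$ on $x=0$, and
\[
\sum_{j=0}^{N-1}\|\partial_t^j(U-\hat U)\|_{L^\infty(Q)}\le C\omega.
\]
\end{lemma}

\section{Formation of Amplitude Singularities for Small Continuous Data}

\subsection{Main results}\label{sec:main}

\begin{theorem}\label{thm1}
Let $\gamma>1$, $\eps>0$, and $T>0$, and let $(v_*,u_*,S_*)$ be a constant state with $v_*>0$. Choose either of the following two behaviors as $t\uparrow T$:
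\begin{enumerate}
\item[\rm(A)] $\rho(t,0)$, $p(t,0)$, $\theta(t,0)$, and $|u(t,0)|$ tend to infinity;
\item[\rm(B)] $\rho(t,0)$, $p(t,0)$, and $\theta(t,0)$ tend to zero.
\end{enumerate}
Then there is a shock-free solution on $[0,T)\times\RR$ with that behavior and with the following properties:
\begin{enumerate}
\item[\rm(i)] It equals $(v_*,u_*,S_*)$ for $x$ outside a fixed bounded interval.
\item[\rm(ii)] The functions $u_0$ and $p_0$ are Lipschitz, $S_0\in C(\RR)\cap C^\infty(\RR\setminus\{0\})$, and
\[
\|(v_0-v_*,u_0-u_*,S_0-S_*)\|_{L^\infty}+{\rm TV}(u_0)+{\rm TV}(p_0)\le\eps.
\]
\item[\rm(iii)] For $T'\le T$, every entropy solution on $[0,T')\times\RR$ with the same data and with bounded pressure coincides with it almost everywhere.
\end{enumerate}
In particular, in case {\rm(A)} the data admit no entropy solution with bounded pressure on $[0,T)\times\RR$.
\end{theorem}

For the second theorem, we identify a datum with $(\log v_0,u_0,S_0)$. Let $X$ be the Banach space of bounded continuous maps $\RR\to\RR^3$, with the uniform norm.

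\begin{theorem}\label{thm2}
Let $\gamma>1$. The set of data in $X$ that admit an entropy solution with bounded pressure on some nonempty rectangle $[0,\tau)\times I$ is meager in $X$. The same holds in the closed affine subspace of data that tend to a given constant state as $|x|\to\infty$.
\end{theorem}

The flow in $x>0$ is supplied by the next proposition, proved in \S4. The signs $\iota=1$ and $\iota=-1$ correspond to (A) and (B).

\begin{proposition}\label{half}
Let $\iota\in\{1,-1\}$ and $0<\delta<\frac12$. There is a function $\sigma\in C([0,\infty))\cap C^\infty((0,\infty))$, with $|\sigma-1|\le\delta$, $\sigma(0)=1$, and $\sigma=1$ for $x\ge1$, and there is a $C^1$ solution $U$ of \eqref{sys} on $[-1,0)\times[0,\infty)$, with the following properties. Write $a^0(t)=a(t,0)$ and $b(t)=(u+a)(t,0)$.
\begin{enumerate}
\item[\rm(i)] $U=(1,0)$ near $t=-1$ and for $x\ge2$. For each $\tau>0$, the functions $U,U_t,U_x,1/a$ are bounded on $\{t\le-\tau\}$. The trace $U(\cdot,0)$ is smooth.
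\item[\rm(ii)] The function $b$ is nondecreasing, has a finite limit $b_*$ at $t=0$, and is constant near each point of some sequence $t_k\uparrow0$.
\item[\rm(iii)] For $-1\le t<0$,
\begin{equation}\label{trace}
|t|\,|U_t(t,0)|\le\delta a^0(t),\qquad b_*-b(t)\le\delta a^0(t),\qquad|t|\,a^0(t)^\kappa\le2^\kappa.
\end{equation}
\item[\rm(iv)] $a^0(t)^\iota\to\infty$ as $t\uparrow0$.
\end{enumerate}
\end{proposition}

\subsection{Proof of Theorem \ref{thm1}: The left oriented problem}
We construct the solution here; part (iii) is proved in \S5. By the invariances in \S2, it suffices to work with the state $(a,u,\sigma)=(1,0,1)$ on the time interval $[-1,0)$.

Fix $\delta\le(\kappa2^\kappa)^{-1}$ and take $(\sigma,U)$ from Proposition \ref{half}. Extend $\sigma$ by $1$ to $x<0$, and extend the trace $U(\cdot,0)$ by $(1,0)$ to $t<-1$. It remains to continue $U$ to $x<0$, which we do in four steps.

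\step{1}{A mixed problem in the $x$-direction}
Fix $k$. We solve \eqref{diag} in $\{t\le t_k,\ x\le0\}$, with $-x$ as the evolution variable and with
\begin{equation}\label{side}
U|_{x=0}=U(\cdot,0),\qquad s|_{t=t_k}=b(t_k).
\end{equation}
As $x$ decreases, forward characteristics enter through $t=t_k$ and backward characteristics leave through it. The data are compatible to all orders, because $b$ is constant near $t_k$. So a smooth solution exists for small $|x|$. We estimate it on its maximal interval of existence.

Follow the two characteristics through a point $(t,x)$ in the direction of increasing $x$. The backward one meets $x=0$ at a time $t_-\le t$. The forward one meets $x=0$ or $t=t_k$ at a time $t_+\in[t,t_k]$. Hence $s(t,x)=b(t_+)$ and $r(t,x)=r(t_-,0)$, so that
\[
a(t,x)=a^0(t_-)+\tfrac12\big(b(t_+)-b(t_-)\big).
\]
By the monotonicity of $b$ and by \eqref{trace},
\begin{equation}\label{abound}
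a^0(t_-)\le a(t,x)\le2a^0(t_-).
\end{equation}
In particular, $U$ and $1/a$ are bounded on $\{t\le-\tau\}$ for each $\tau>0$, uniformly in $k$.

\step{2}{Gradient estimates}
Along either family, $m(a)\,|{\rm d}x|=\frac\kappa2a^{\kappa/2-1}|{\rm d}t|$. On the backward characteristic issuing from $(t_-,0)$, estimates \eqref{trace} and \eqref{abound} give
\[
|\beta(t_-,0)|\int m(a)\,|{\rm d}x|
\le\frac{\delta\,a^0(t_-)^{1-\kappa/2}}{|t_-|}\cdot\frac\kappa2\,2^\kappa a^0(t_-)^{\kappa/2-1}|t_-|\le\frac12.
\]
Integrating \eqref{ric}, we find
\begin{equation}\label{beta}
|\beta(t,x)|\le2|\beta(t_-,0)|.
\end{equation}

On $t=t_k$ we have $s_x=0$, hence $\alpha=0$. On $x=0$ we have $\alpha\ge0$, because $b'\ge0$. By \eqref{ric}, either $\alpha(t,x)=0$, or the forward characteristic reaches $(t_+,0)$ with $\alpha(t_+,0)>0$ and
\begin{equation}\label{alpha}
\frac1{\alpha(t,x)}=\frac1{\alpha(t_+,0)}+\int_x^0m(a)\dd x'.
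\end{equation}
Thus $0\le\alpha\le\sup_{t\le t_k}\alpha(t,0)$. Together with \eqref{diag}, \eqref{abound}, and \eqref{beta}, this bounds the solution in $C^1$. It therefore exists for all $x\le0$.

The gradient bounds on $\{t\le-\tau\}$ are also uniform in $k$. For $\beta$, this follows from \eqref{beta}. For $\alpha$, if $t_+\le-\tau/2$, then $\alpha(t,x)\le\sup_{t'\le-\tau/2}\alpha(t',0)$. If $t_+>-\tau/2$, the characteristic crosses the time interval $[-\tau,-\tau/2]$. By Step 1, the integral in \eqref{alpha} is then at least a positive constant depending on $\tau$ but not on $k$.

\step{3}{The far field}
By \eqref{abound} and the last inequality in \eqref{trace}, a backward characteristic with $t_-\ge-1$ travels a distance at most $(2a^0(t_-))^\kappa|t_-|\le4^\kappa$. For $x<-4^\kappa$ we therefore have $t_-<-1$, so $r=-1$ and $a\le2$.

Put $x_1=-(4^\kappa+2^\kappa+1)$. If $x\le x_1$ and $t\ge-1$, the forward characteristic through $(t,x)$ cannot reach $x=0$ by time $t_k$. Hence $s(t,x)=b(t_k)$ there.

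\step{4}{Passage to the limit}
By the Arzel\`a--Ascoli theorem, a subsequence converges locally uniformly on $\{t<0,\ x\le0\}$ as $k\to\infty$. The limit is bounded and Lipschitz, with $a$ bounded below, on each set $\{t\le-\tau\}$. It solves \eqref{E1}--\eqref{E2} and has the trace $U(\cdot,0)$. Joined to $U$, it is a shock-free solution on $[-1,0)\times\RR$.

At $t=-1$ and for $x\le0$, we have $r=-1$, while $s$ decreases monotonically in $x$ from $b_*$ to $1$, since $\alpha\ge0$. Here $b_*\le1+\delta$, by \eqref{trace}. Moreover $(s,r)=(b_*,-1)$ for $x\le x_1$ and $-1\le t<0$.

In $x\le x_1$ we replace this constant state by a forward rarefaction wave. That is, we keep $r=-1$ and solve $s_t+(\frac{s+1}2)^\kappa s_x=0$, with smooth nondecreasing data at $t=-1$ that equal $1$ far to the left and equal $b_*$ for $x\ge x_1-2^\kappa-1$. This wave is smooth for all $t\ge-1$ and does not reach $x_1$ before $t=0$.

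The resulting solution satisfies (i). Its data differ from the constant state by $O(\delta)$, and ${\rm TV}(u_0)+{\rm TV}(p_0)=O(\delta)$, so (ii) holds for small $\delta$. Finally, $\sigma(0)=1$ and $u(t,0)=b(t)-a^0(t)$. Hence (A) or (B) follows from \eqref{asigma} and Proposition \ref{half}(iv). \qed

\section{Amplification Phenomenon and the Flow in the Nonisentropic Region}

This section proves Proposition \ref{half}. We establish amplification for linear sound waves in \S4.1, transfer it to the Euler equations in \S4.2, and superpose infinitely many echoes in \S4.3.

\subsection{The linear problem in a characteristic triangle}\label{sec:lin}
The linearization of \eqref{sys} at $(1,0)$ is
\begin{equation}\label{lin}
\sigma\dot a_t+\dot u_x=0,\qquad\dot u_t+\dot a_x=0.
\end{equation}
Introduce the travel time $y$ by ${\rm d}y=\sqrt\sigma\dd x$, and set
\[
w(y)=\tfrac14\log\sigma,\qquad f=\sigma^{1/4}\dot a+\sigma^{-1/4}\dot u,\qquad g=\sigma^{1/4}\dot a-\sigma^{-1/4}\dot u.
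\]
Then \eqref{lin} becomes
\[
f_t+f_y=w'g,\qquad g_t-g_y=-w'f.
\]

Let $w\in C_c^\infty((-L,0))$. We pose this system in the triangle
\[
\Delta_L=\{(t,y):-L\le y\le0,\ |t|\le-y\},
\]
with $f(t,-L)=h(t)$ and with $g=0$ on the front $t=y$. In integral form,
\begin{equation}\label{int}
\begin{split}
f(t,y)&=h(t-y-L)+\int_{-L}^yw'(z)\,g(t-y+z,z)\dd z,\\
g(t,y)&=-\int_y^{(t+y)/2}w'(z)\,f(t+y-z,z)\dd z.
\end{split}
\end{equation}
Both integrals run backward in time inside $\Delta_L$, so this is a Volterra system. For continuous $h$, iteration gives a unique continuous solution, and
\begin{equation}\label{volt}
\|f\|_\infty,\ \|g\|_\infty\le\exp\big(2L\|w'\|_\infty\big)\|h\|_\infty,\qquad\|g\|_\infty\le C(w,L)\|h\|_{L^1}.
\end{equation}
For the second estimate, use $f-h(t-y-L)$ and $g$ as unknowns. They solve the same Volterra system with a source bounded by $\|w'\|_\infty\|h\|_{L^1}$.

Define the \emph{echo of a unit step} by
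\[
\cR(w)=g(L,-L)\qquad\text{for }h\equiv1.
\]
It does not depend on $L$, provided that ${\rm supp}\,w\subset(-L,0)$. It is invariant under dilations $w\mapsto w(\cdot/\ell)$, and $\cR(-w)=-\cR(w)$.

\begin{lemma}\label{echo}
For any $\eps,M>0$, there is $w\in C_c^\infty((-\infty,0))$ with $\|w\|_\infty\le\eps$ and $\cR(w)>M$.
\end{lemma}

\begin{proof}
The proof has three steps.

\step{1}{One layer gives a positive echo}
Let $\chi\in C_c^\infty((-\frac18,\frac18))$ be real, even, and nonzero. Put
\[
\varphi=\chi*\chi,\qquad\psi(y)=\varphi(y+1)+\varphi(y+2),
\]
and note that $\hat\varphi\ge0$. Take $L=3$, $h\equiv1$, and $w=\mu\psi$. The iteration for \eqref{int} gives $f=1+\mu^2f_2+O(\mu^4)$ and $g=\mu g_1+O(\mu^3)$, where
\[
g_1(t,y)=\psi(y)-\psi\big(\tfrac{t+y}2\big),\qquad
f_2(-y,y)=\tfrac12\psi(y)^2-\int_{-3}^y\psi'(z)\psi(z-y)\dd z.
\]
Since $\int\psi'=\int\psi'\psi^2=0$, it follows that
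\[
\cR(\mu\psi)=-\mu\int_{-3}^0\psi'(y)f(-y,y)\dd y
=\mu^3\iint_{z<y}\psi'(y)\psi'(z)\psi(z-y)\dd z\dd y+O(\mu^5).
\]
The integrand vanishes unless $y$ and $z-y$ lie in the bump at $-1$ and $z$ lies in the bump at $-2$. So the double integral equals
\[
\iint\varphi'(y)\varphi'(z)\varphi(z-y)\dd z\dd y=\frac1{2\pi}\int\xi^2\hat\varphi(\xi)^3\dd\xi>0.
\]
For small $\mu>0$, the function $w_0=\mu\psi$ therefore satisfies $\|w_0\|_\infty\le\eps$ and $\cR(w_0)>0$. Its support lies in $(-3,-\frac12)$.

\step{2}{Echoes from separated scales add}
We claim that, for every $w_1\in C_c^\infty((-1,0))$,
\begin{equation}\label{add}
\lim_{\ell\downarrow0}\cR\big(w_0+w_1(\cdot/\ell)\big)=\cR(w_0)+\cR(w_1).
\end{equation}
Let $\ell<\frac14$. Let $(f,g)$ and $(f^0,g^0)$ be the solutions in $\Delta_3$, with $h\equiv1$, for $w_0+w_1(\cdot/\ell)$ and for $w_0$. Denote their difference by $(F,G)$.

The part of $\Delta_3$ where $t+y\le-2\ell$ lies in $\{y\le-\ell\}$, and \eqref{int} is a closed system on it. Hence $F=G=0$ there. Consider next the strip
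\[
\Sigma=\Delta_3\cap\{t+y\ge-2\ell,\ y\le-\ell\}.
\]
For $(t,y)\in\Sigma$, only $z\in[y-\ell,y]$ contributes to the integral for $F$. Therefore
\begin{equation}\label{Fsmall}
\sup_\Sigma|F|\le\ell\|w_0'\|_\infty\sup_\Sigma|G|,\qquad F(t,-\ell)=0\quad\text{for }|t|\le\ell.
\end{equation}
The last identity holds because $w_0=0$ on $[-2\ell,0]$.

The function $f^0$ is continuous and equals $1$ on the front. So $f(t,-\ell)=1+o(1)$, uniformly for $|t|\le\ell$. In the small triangle $\Delta_\ell$, the pair $(f,g)$ solves the dilated problem for $w_1$ with this incoming wave. By linearity and \eqref{volt}, $g(\cdot,-\ell)$ is bounded uniformly in $\ell$, and
\[
g(\ell,-\ell)=\cR(w_1)+o(1).
\]
Since $g^0=0$ in $\Delta_\ell$, we have on $\Sigma$
\[
G(t,y)=g(t+y+\ell,-\ell)-\int_y^{-\ell}w_0'(z)F(t+y-z,z)\dd z.
\]
With \eqref{Fsmall}, this gives $\sup_\Sigma|G|=O(1)$ and then $\sup_\Sigma|F|=O(\ell)$. Hence $G(3,-3)=\cR(w_1)+o(1)$, which is \eqref{add}.

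\step{3}{Iteration}
The two summands in \eqref{add} have disjoint supports, so their sum is bounded by $\eps$ if $w_1$ is. After a dilation, the sum can serve as a new $w_1$. Each repetition increases $\cR$ by at least $\frac12\cR(w_0)$, so finitely many repetitions prove the lemma.
\end{proof}

\subsection{Amplification for the Euler equations}

\begin{lemma}\label{block}
Let $\iota\in\{1,-1\}$, $0<\eps,\delta<\frac12$, and $M>0$. There is an admissible pair $(\sigma^\sharp,b^\sharp)$, with solution $U^\sharp$, such that
\begin{equation}\label{blockest}
|\sigma^\sharp-1|\le\eps,\qquad\tfrac34<a^\sharp<\tfrac43,\qquad|U^\sharp_t|<\delta a^\sharp\qquad\text{on }Q,
\end{equation}
and such that its strength $\eta=b^\sharp(0)-1$ satisfies
\begin{equation}\label{gain}
\iota\log a^\sharp(0,0)>M\eta>0.
\end{equation}
\end{lemma}

\begin{proof}
By Lemma \ref{echo} and the symmetries of $\cR$, there is $w\in C_c^\infty((-\frac12,0))$ with $|\exp(4w)-1|\le\eps$ and $\iota\cR(w)>2M+1$. Take $L=\frac12$. Let $h$ be smooth and nondecreasing, with $h=0$ near $-\frac12$ and $h=1$ near $\frac12$. If $\|h-1\|_{L^1}$ is small, then \eqref{volt} shows that the corresponding solution still satisfies $\iota g(\frac12,-\frac12)>2M+1$.

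Define $x=\int_{-1/2}^y\exp(-2w)$ and $\sigma^\sharp(x)=\exp(4w(y))$, and shift the time interval $[-\frac12,\frac12]$ to $[-1,0]$. Let $\dot U$ be the smooth solution of \eqref{lin} on $Q$ with zero initial data and with $\dot u+\dot a=h(t+\frac12)$ on $x=0$. It vanishes ahead of the front, so in the triangle it is given by \eqref{int}. Since $\dot a=\frac12(f+g)$ at $x=0$, we obtain
\[
\iota\,\dot a(0,0)>M.
\]

Now put $\hat U=(1,0)+\eta\dot U$. Its residual
\[
\cE=\eta\big(A(x,1+\eta\dot a)-A(x,1)\big)\dot U_t
\]
has bounded support, vanishes near $t=-1$, and is $O(\eta^2)$ together with each of its time derivatives. For small $\eta>0$, Lemma \ref{stab} with $N=2$ shows that $\sigma^\sharp$ and $b^\sharp(t)=1+\eta h(t+\frac12)$ form an admissible pair. It also shows that $U^\sharp-\hat U$ and its first time derivative are $O(\eta^2)$. Both \eqref{blockest} and \eqref{gain} follow when $\eta$ is small.
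\end{proof}

The next lemma inserts a very small copy of one admissible pair at the corner $(0,0)$ of another.

\begin{lemma}\label{insert}
Let $(\sigma,b)$ and $(\sigma^\sharp,b^\sharp)$ be admissible, with solutions $U$ and $U^\sharp$. Put $\lambda=a(0,0)$, extend $b^\sharp$ by $1$ to $t<-1$, and define
\[
\sigma^\ell(x)=\sigma(x)\,\sigma^\sharp\Big(\frac{x}{\lambda^\kappa\ell}\Big),\qquad
b^\ell(t)=b(t)+\lambda\big(b^\sharp(t/\ell)-1\big).
\]
Then $(\sigma^\ell,b^\ell)$ is admissible for small $\ell>0$. As $\ell\downarrow0$, its solution $U^\ell$ satisfies
\begin{align}
&\sup_{Q\cap\{t\le-\ell\}}|\partial_t^j(U^\ell-U)|\to0\qquad\text{for every }j\ge0,\label{outer}\\
&\lambda^{-1}a^\ell(\ell t,0)\to a^\sharp(t,0),\qquad\lambda^{-1}\ell\,U^\ell_t(\ell t,0)\to U^\sharp_t(t,0),\label{inner}
\end{align}
where the limits in \eqref{inner} are uniform for $t\in[-1,0]$.
\end{lemma}

\begin{proof}
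For small $\ell$, the two factors of $\sigma^\ell$ differ from $1$ on disjoint sets, so $\sigma^\ell$ is a profile.

\step{1}{Adding the layer}
Regard $U$ as an approximate solution for $\sigma^\ell$. Its residual is $((\sigma^\ell-\sigma)a^{-\kappa}a_t,0)$. This vanishes near $t=-1$ and is supported in an $x$-interval of length $O(\ell)$. Each of its time derivatives is therefore $O(\ell^{1/2})$ in $L^2$. By Lemma \ref{stab}, the pair $(\sigma^\ell,b)$ is admissible, and its solution $V^\ell$ satisfies
\begin{equation}\label{Vl}
\|\partial_t^j(V^\ell-U)\|_{L^\infty(Q)}=O(\ell^{1/2})\qquad\text{for each fixed }j\ge0.
\end{equation}

\step{2}{Adding the compression}
On $Q$, define
\[
\tilde V(t,x)=(\tilde a,\tilde u)=\lambda^{-1}\big(V^\ell(\ell t,\lambda^\kappa\ell x)-(0,u(0,0))\big).
\]
This solves \eqref{sys} with the profile $\tilde\sigma(x)=\sigma(\lambda^\kappa\ell x)\sigma^\sharp(x)$. By \eqref{Vl}, $\tilde a$ is bounded above and below uniformly in $\ell$, and $\partial_t^j\tilde V=O(\ell^j)$ on $Q$ for $j\ge1$. On $\{x\le2\}$, we have $\tilde V\to(1,0)$ uniformly, and $\tilde\sigma=\sigma^\sharp$ for small $\ell$.

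Set $\hat U=\tilde V+U^\sharp-(1,0)$. For $x\ge2$, and near $t=-1$, this equals $\tilde V$ and has zero residual. For $x\le2$, its residual is
\[
\cE=\big(A(x,\hat a)-A(x,\tilde a)\big)\tilde V_t+\big(A(x,\hat a)-A(x,a^\sharp)\big)U^\sharp_t.
\]
Since $\hat a-a^\sharp=\tilde a-1$, both terms tend to zero uniformly, together with each of their time derivatives. Lemma \ref{stab} applies with $N=2$ and with $\Lambda$ independent of $\ell$. It gives an exact solution that equals $\tilde V$ near $t=-1$ and differs from $\hat U$ by $o(1)$, together with its first time derivative.

Undo the scaling and join this solution to $V^\ell$ at $t=-\ell$. The result is a smooth solution $U^\ell$ on $Q$ with boundary value $b^\ell$. Now \eqref{outer} follows from \eqref{Vl}, and \eqref{inner} follows from the form of $\hat U$.
\end{proof}

\subsection{Proof of Proposition \ref{half}}
For each $n\ge1$, let $(\sigma_n^\sharp,b_n^\sharp)$ be given by Lemma \ref{block}, with the given $\iota$ and $\delta$, with $\eps=\delta/n$, and with $M=M_n:=8^{n+1}/\delta$. Denote its strength by $\eta_n$. We proceed in three steps.

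\step{1}{Induction}
We construct admissible pairs $(\sigma_k,b_k)$, with solutions $U_k$, such that
\begin{equation}\label{I0}
|t|\,|\partial_tU_k(t,0)|<\delta a_k(t,0)\qquad\text{on }[-1,0].
\end{equation}
Write $\lambda_k=a_k(0,0)$. We start from $\sigma_0\equiv1$, $b_0\equiv1$, $U_0\equiv(1,0)$, and $\ell_0=1$.

Given the pair with index $k-1$, set
\[
n=n(k)=\lfloor\iota\log_2\lambda_{k-1}\rfloor+1.
\]
Obtain $(\sigma_k,b_k)$ by inserting $(\sigma_n^\sharp,b_n^\sharp)$ as in Lemma \ref{insert}, at a scale $\ell_k$. We take $\ell_k$ so small that the following hold:
\begin{itemize}
\item $\ell_k\le\ell_{k-1}/2$ and $\lambda_{k-1}^\kappa\ell_k\le1$;
\item $b_{k-1}$ is constant on $[-2\ell_k,0]$;
\item the new layer lies in $(0,1/k)$, to the left of all earlier layers.
\end{itemize}
By \eqref{blockest}--\eqref{inner}, we can also require
\begin{align}
&\sum_{j=0}^k\ \sup_{Q\cap\{t\le-\ell_k\}}|\partial_t^j(U_k-U_{k-1})|\le2^{-k-1}\min_{i<k}\,\min_Qa_i,\label{I1}\\
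&\tfrac34<a_k(t,0)/\lambda_{k-1}<\tfrac43\qquad\text{for }-\ell_k\le t\le0,\label{I2}\\
&\iota\log(\lambda_k/\lambda_{k-1})>M_n\eta_n.\label{I3}
\end{align}
Inequality \eqref{I0} persists for small $\ell_k$. On $[-1,-\ell_k]$, this follows from \eqref{outer} and the strict inequality for $U_{k-1}$ on the compact interval $[-1,0]$. On $[-\ell_k,0]$, it follows from \eqref{inner} and \eqref{blockest}. By \eqref{I3}, the sequence $\iota\log\lambda_k$ increases from $0$, so $n(k)\ge1$ and the induction continues.

\step{2}{The total strength of the compressions}
As long as $n(k)=n$, each step increases $\iota\log\lambda_k$ by at least the fixed amount $M_n\eta_n$. So each value of $n$ is used only finitely often, and
\begin{equation}\label{div}
n(k)\to\infty,\qquad\lambda_k^\iota\to\infty.
\end{equation}
By \eqref{I2}, the total increase over the steps with $n(k)=n$ is at most $\log2+\log\frac43<1$. In these steps $2^{-n}\le\lambda_{k-1}\le2^n$. Hence \eqref{I3} gives
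\[
\sum_{k:\,n(k)=n}\lambda_{k-1}\eta_n\le\frac{2^n}{M_n}=\frac\delta8\,4^{-n}.
\]
Summing over $n\ge n(k)$, we obtain
\begin{equation}\label{tail}
\sum_{j\ge k}\lambda_{j-1}\eta_{n(j)}\le\frac\delta6\,4^{-n(k)}\le\frac\delta2\,\lambda_{k-1}.
\end{equation}

\step{3}{The limit}
The layers are disjoint, accumulate only at $x=0$, and have amplitudes at most $\delta/n(k)\to0$. So $\sigma_k$ converges uniformly to a function $\sigma$ with the stated properties.

By \eqref{I1}, $U_k$ and all its time derivatives converge uniformly on each set $\{t\le-\tau\}$. The limit $U$ satisfies $a\ge\frac12\min_Qa_k$ for $t\le-\ell_{k+1}$. By \eqref{sys}, the derivatives $\partial_xU_k$ converge as well. Thus $U$ is a $C^1$ solution. Every $U_k$ equals $(1,0)$ for $t\le-\ell_1$ and for $x\ge2$, and (i) follows.

We have
\[
b(t)=1+\sum_{j\ge1}\lambda_{j-1}\big(b^\sharp_{n(j)}(t/\ell_j)-1\big),
\]
so (ii) holds with $t_k=-\ell_k$, by \eqref{tail}. From \eqref{I1} and \eqref{I2},
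\begin{equation}\label{compare}
\tfrac12\lambda_{k-1}\le a^0(t)\le2\lambda_{k-1}\qquad\text{for }-\ell_k\le t\le-\ell_{k+1},\quad k\ge1.
\end{equation}
With \eqref{div}, this proves (iv).

The first inequality in \eqref{trace} is the limit of \eqref{I0}. On $[-\ell_k,-\ell_{k+1}]$, the difference $b_*-b(t)$ is at most the left side of \eqref{tail}, so the second inequality follows from \eqref{compare}. The third follows from \eqref{compare} and $\lambda_{k-1}^\kappa\ell_k\le1$. On $[-1,-\ell_1]$, these two inequalities hold because $a^0=1$ and $b_*-1\le\delta/2$. This proves (iii). \qed

\section{Nonexistence of Bounded Entropy Solutions}

\subsection{Stability of shock-free solutions}
We use the relative entropy method of Dafermos \cite{Dafermos79} and DiPerna \cite{DiPerna79}; see \cite{CFL} for its use in gas dynamics. The usual statement assumes that the reference solution is Lipschitz. Our entropy is only continuous, so we check that its $x$-derivative is never needed.

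Given a shock-free solution $(\bar v,\bar u,\bar S)$, define
\[
\cH=\tfrac12(u-\bar u)^2+e-\bar e+\bar p(v-\bar v)-\bar\theta(S-\bar S).
\]
By \eqref{gas}, with $\Phi(z)=z-1-\log z\ge0$,
\begin{equation}\label{H}
\cH=\tfrac12(u-\bar u)^2+\bar e\,\Phi(e/\bar e)+\bar p\bar v\,\Phi(v/\bar v).
\end{equation}

\begin{lemma}\label{ws}
Let $(\bar v,\bar u,\bar S)$ be shock-free on $[0,T)\times\RR$, and let $t_1<T$ and $M>0$. There is a constant $C_1$, depending only on $M$, on the gas, and on the range of $(\bar v,\bar S)$ over $[0,t_1]\times\RR$, with the following property. If $(v,u,S)$ is an entropy solution on $[0,t_1)\times I$ with $p\le M$, and if $[-R,R]\subset I$, then $(p-\bar p)^2\le C_1\cH$ and, for almost every $t<t_1$,
\begin{equation}\label{cone}
\int_{|x|\le R-C_1t}\cH(t,x)\dd x\le\exp\big(C_1t\|\bar u_x\|_{L^\infty([0,t_1]\times\RR)}\big)\int_{|x|\le R}\cH(0,x)\dd x.
\end{equation}
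\end{lemma}

\begin{proof}
Write
\[
\cH=\big(e+\tfrac12u^2\big)-\bar uu+\bar pv-\bar\theta S+\Psi,\qquad
\Psi=\tfrac12\bar u^2-\bar e-\bar p\bar v+\bar\theta\bar S.
\]
Then $\Psi_t=\bar u\bar u_t-\bar v\bar p_t+\bar S\bar\theta_t$.

Let $\phi\ge0$ be a test function. We test \eqref{E1}, \eqref{E2}, \eqref{E3}, and the entropy inequality with $\bar p\phi$, $\bar u\phi$, $\phi$, and $\bar\theta\phi$, respectively. The first two are Lipschitz. The last is continuous and has a bounded time derivative. This suffices after mollification, because the entropy inequality contains no $x$-derivative. Using $\bar u_t+\bar p_x=0$, we obtain, in the weak sense and with the initial value $\cH(0,\cdot)$,
\[
\cH_t+\big((p-\bar p)(u-\bar u)\big)_x\le\bar p_t(v-\bar v)-\bar\theta_t(S-\bar S)-\bar u_x(p-\bar p).
\]
Regard $p$ and $\theta$ as functions of $(v,S)$, so that $\theta_v=-p_S$. Then $\bar p_t=\bar p_v\bar u_x$ and $\bar\theta_t=-\bar p_S\bar u_x$. The right side therefore equals $-\bar u_xP$, where
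\[
P=p-\bar p-\bar p_v(v-\bar v)-\bar p_S(S-\bar S).
\]

We claim that
\[
|P|+(p-\bar p)^2+|(p-\bar p)(u-\bar u)|\le C_1\cH.
\]
If $e/\bar e$ and $v/\bar v$ both lie in $[\frac12,2]$, this follows from \eqref{H} and Taylor's formula. Otherwise \eqref{H} gives $\cH\ge c\,(1+v+|S|+(u-\bar u)^2)$ for some $c>0$, and the claim follows from $0<p\le M$.

Integration over the trapezoid with sides $|x|=R-C_1t$ and Gronwall's inequality now give \eqref{cone}.
\end{proof}

If the two solutions have the same data, then $\cH(0,\cdot)=0$. Letting $R\to\infty$ and $t_1\uparrow T'$ proves Theorem \ref{thm1}(iii). The proof of Theorem \ref{thm1} is now complete.

\subsection{Proof of Theorem \ref{thm2}: Generic data}
For an interval $I$ with rational endpoints and an integer $M\ge1$, let $E_{I,M}$ be the set of data that admit an entropy solution on $[0,1/M)\times I$ with $p\le M$. The set in the theorem is the union of these countably many sets. So it suffices to show that each $E_{I,M}$ is nowhere dense. After a translation, we may assume that $0\in I$.

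Let $Z_0\in X$ and $\eps>0$. By continuity, we can change $Z_0$ inside $I$, by less than $\eps$, so that it equals a constant state on some interval $[-d,d]\subset I$.

Take the solution of Theorem \ref{thm1}(A) for this state, with $T=1$ and with data within $\eps$ of the constant in $X$. By (A) and continuity, there are $t_1<1$ and a nonempty open rectangle $B\subset(0,t_1)\times(-1,1)$ on which its pressure exceeds $M+1$. Let $C_1$ be the constant of Lemma \ref{ws}. Choose $R\ge1+C_1$ so large that the data of this solution are constant outside $[-R,R]$.

Dilate the solution by a factor $\ell<\min\{d/R,1/M\}$, and call the result $(\bar v,\bar u,\bar S)$. The dilation does not change the range, so $C_1$ is unchanged. Let $Z_1\in X$ equal the dilated data on $[-d,d]$ and the modified $Z_0$ elsewhere. Then $Z_1$ lies within $2\eps$ of the original datum.

Suppose that $Z\in E_{I,M}$ and $\|Z-Z_1\|_X\le1$. Apply Lemma \ref{ws} with base $[-\ell R,\ell R]$, up to time $\ell t_1$. The trapezoid contains $\ell B$, on which $\bar p-p\ge1$. Therefore
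\[
|\ell B|\le\iint_{\ell B}(p-\bar p)^2\dd x\dd t\le C\int_{-\ell R}^{\ell R}\cH(0,x)\dd x\le C'\|Z-Z_1\|_X^2,
\]
with $C'$ independent of $Z$. Hence some ball around $Z_1$ does not meet $E_{I,M}$, and $E_{I,M}$ is nowhere dense.

We changed $Z_0$ only on a bounded interval, so the argument also applies to data with a prescribed limit at infinity. \qed

\section{Additional Remarks}

\subsection{The variation of the entropy}
The entropy in Theorem \ref{thm1} has infinite total variation. Indeed, if $\|w'\|_{L^1}\le\frac12$ and $h\equiv1$, then \eqref{int} gives $\|f\|_\infty\le1+\frac12\|g\|_\infty$ and $\|g\|_\infty\le\frac12\|f\|_\infty$, so $|\cR(w)|\le\frac23$. Each of our infinitely many layers has $|\cR(w)|>1$, and hence $\|w'\|_{L^1}>\frac12$.

Our results are therefore consistent with \cite{CYZ,Glimm,TY}. They show that, in Glimm's theorem for \eqref{E1}--\eqref{E3}, small variation of the entropy cannot be replaced by small oscillation, even if the velocity and pressure keep their small variation. They do not decide what happens for large data of finite variation or for H\"older continuous entropy. Nor do they exclude weak solutions with unbounded pressure.

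\subsection{Eulerian coordinates}
For the solutions of Theorem \ref{thm1}, define the position $Y(t,x)$ by $Y_x=v$ and $Y_t=u$. The map $(t,x)\mapsto(t,Y)$ is bi-Lipschitz on each strip $0\le t\le T'<T$. Bounded weak solutions with density bounded away from zero correspond to each other in the two coordinate systems, and so do their entropy inequalities \cite{Wagner}. Hence the same blowup occurs in Eulerian coordinates. In case (A), the Eulerian problem has no entropy solution on $[0,T)\times\RR$ whose values $(\rho,u,\theta)$ stay in a compact subset of $\{\rho>0,\ \theta>0\}$.

\appendix
\section{Stability of the Mixed Problem Uniformly in the Entropy Profile}

We prove Lemma \ref{stab} by the standard energy method. We differentiate only in time, so that $\sigma$ is never differentiated. Constants depend only on $N$, $\Lambda$, and $\kappa$.

\step{1}{The equations for the difference}
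Since $\hat U$ is an exact solution near $t=-1$, the initial and boundary data taken from $\hat U$ are compatible to all orders. Let $U$ be the maximal smooth solution with these data, and put $W_j=\partial_t^j(U-\hat U)$. These functions vanish near $t=-1$ and for large $x$. Their components satisfy $W_j^1+W_j^2=0$ on $x=0$. Set
\[
E(t)=\sum_{j=0}^N\|W_j(t,\cdot)\|_{L^2},\qquad D(t)=\sum_{j=0}^{N-1}\|W_j(t,\cdot)\|_{L^\infty}.
\]
We work on a time interval starting at $-1$ on which $D\le1/(2\Lambda)$. There $A=A(x,a)$ is bounded and uniformly positive definite, and $|\partial_tA|\le C$.

For $0\le j\le N$, we have
\begin{equation}\label{Wj}
A\,\partial_tW_j+J\partial_xW_j=F_j,
\end{equation}
where
\[
F_j=-\partial_t^j\cE-\partial_t^j\big[(A(x,a)-A(x,\hat a))\hat U_t\big]-\sum_{i=1}^j\binom ji(\partial_t^iA)\,W_{j-i+1}.
\]
Apart from $\partial_t^j\cE$, each term of $F_j$ is a bounded function times a nonempty product of components of $W_0,\dots,W_N$, whose indices sum to at most $N+1$. Since $2N>N+1$, at most one factor has index $N$. Estimating a factor of highest index in $L^2$ and the others in $L^\infty$, we get
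\begin{equation}\label{Fj}
\|F_j\|_{L^2}\le C(E+\omega).
\end{equation}

\step{2}{The energy estimate}
Multiply \eqref{Wj} by $2W_j$ and integrate over $x>0$. On $x=0$ we have $W_j\cdot JW_j=-2(W_j^1)^2$, so
\[
\frac{{\rm d}}{{\rm d}t}\int_0^\infty W_j\cdot AW_j\dd x+2W_j^1(t,0)^2\le C(E^2+\omega^2).
\]
Summing over $j$ and applying Gronwall's inequality gives $E\le C\omega$.

\step{3}{The pointwise estimate}
For $j\le N-1$, \eqref{Wj} and \eqref{Fj} give
\[
\|\partial_xW_j\|_{L^2}\le C\big(\|W_{j+1}\|_{L^2}+\|F_j\|_{L^2}\big)\le C\omega.
\]
The Sobolev inequality on the half-line then yields $D\le C\omega$. If $\omega_0$ is small, this improves the assumption $D\le1/(2\Lambda)$. By continuity, the estimates hold on the whole interval of existence.

In particular, $U$, $1/a$, $U_t$, and $U_x=-JAU_t$ stay bounded. The solution therefore extends to all of $Q$, and the lemma is proved. \qed

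\end{document}
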